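# Local rigidity of hypersurfaces with constant mean and scalar curvature, and the biharmonic classification conjecture up to dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every piece of a hypersurface with constant mean and scalar curvature in a four-dimensional space form is isoparametric. In particular, the Cheng–Peng conjecture on minimal hypersurfaces of $\mathbb H^4$ holds. We also prove the Balmuş–Montaldo–Oniciuc classification conjecture for biharmonic hypersurfaces of $\mathbb S^4$, $\mathbb S^5$ and $\mathbb S^6$. Completeness is not assumed.

## 1. Introduction

Let $h$ be the second fundamental form of a hypersurface in a space form of curvature $c$. Put $H=\operatorname{tr}h$ and $S=|h|^2$. When $H$ is constant, the scalar curvature is constant exactly when $S$ is.

**Theorem A.** *A connected hypersurface of $\mathbb S^4$, $\mathbb R^4$ or $\mathbb H^4$ with constant $H$ and $S$ has constant principal curvatures.*

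This was known in the following cases:

- closed hypersurfaces of $\mathbb S^4$, by de Almeida–Brito [1] and Chang [7];
- complete hypersurfaces of $\mathbb R^4$, by Cheng–Wan [9] (see also [10] on the complete case);
- pieces of minimal hypersurfaces of $\mathbb S^4$. This is Bryant's conjecture, recently proved by Qian–Tao [17], building on Chang [6].

Cheng and Peng [8] conjectured that a complete minimal hypersurface of $\mathbb H^4$ with constant $S$ is totally geodesic, and proved $S\le 21/29$. By Cartan's classification, minimal isoparametric hypersurfaces of $\mathbb H^4$ are totally geodesic. So **Theorem A proves the Cheng–Peng conjecture**, even without completeness.

A biharmonic hypersurface is called *proper* if it is not minimal. Balmuş, Montaldo and Oniciuc [2] conjectured the following statement for all $n$.

**Theorem B.** *Let $3\le n\le5$. A connected proper biharmonic hypersurface of $\mathbb S^{n+1}$ is an open part of $\mathbb S^n(1/\sqrt2)$ or of $\mathbb S^k(1/\sqrt2)\times\mathbb S^{n-k}(1/\sqrt2)$ with $2k\ne n$.*

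The conjecture was known for $n=2$ [5], for closed hypersurfaces with $n=3$ [3], and under additional curvature hypotheses. For $n=3,4,5$ the mean curvature was known to be constant [3, 13, 11]. To our knowledge, the classification for $n=4,5$ was open even for closed hypersurfaces. We do not treat $n\ge6$.

**Method.** In their classification of three-dimensional self-shrinkers, Guan and Zhao [12] differentiate the constancy of $S$ repeatedly. This bounds derivatives of $h$ pointwise and yields two fourth-order identities, one ordinary and one weighted by $h$. They compare the two at an extremal limit point. Qian and Tao [17] also use both identities, and prove compactness of fourth-order jets for minimal hypersurfaces of $\mathbb S^4$.

We bound derivatives of all orders and deduce a maximum principle for formal solutions, valid in every dimension. In dimension three, an extremal formal solution has a half-turn symmetry, and the two identities are incompatible along its axis. For Theorem B we apply the maximum principle to the extreme principal curvatures.

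## 2. Identities

Assume that $H$ and $S$ are constant. In a principal frame put $K_{ij}=c+\lambda_i\lambda_j$, $f_3=\operatorname{tr}h^3$, and
$$N=|\nabla h|^2,\qquad G_{kl}=\sum h_{ijk}h_{ijl},\qquad \mathscr J=\sum h_{ijkl}h_{ijm}h_{klm}.$$
Let $C,A,B,A_3,B_3$ be the sums of $h_{ijk}^2$ with weights $\lambda_i,\ \lambda_i^2,\ \lambda_i\lambda_j,\ \lambda_i^3,\ \lambda_i^2\lambda_j$, respectively. Write $D_h=\sum h_{ij}\nabla_i\nabla_j$.

Differentiating $H$ and $S$ and using the Ricci identity gives
$$\begin{gathered}\sum_i h_{iik}=\sum_i\lambda_ih_{iik}=\sum_i h_{iikl}=0,\qquad \sum_i\lambda_ih_{iikl}=-G_{kl},\\ h_{iijj}-h_{jjii}=(\lambda_i-\lambda_j)K_{ij}.\end{gathered}\tag{1}$$
Simons' identities are
$$\begin{gathered}\Delta h=(nc-S)h+Hh^2-cHI,\\ N=-\sum_{i<j}(\lambda_i-\lambda_j)^2K_{ij}=S(S-nc)+cH^2-Hf_3.\end{gathered}\tag{2}$$
The ordinary and weighted fourth-order identities are
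$$\tfrac12\Delta N=|\nabla^2h|^2+((2n+3)c-S)N-3(A-2B)+3HC,\tag{3}$$
$$\tfrac12D_hN=\sum\lambda_lh_{ijkl}^2-3\mathscr J+3(S+c)C+(2cH-f_3)N-3A_3+6B_3.\tag{4}$$

Identity (3) is the standard constant mean curvature form of the Peng–Terng identity [16]. For $c=0$, identity (4) is the last display in the proof of [12, Lemma 3.1]. That proof uses only the Gauss and Codazzi equations and $\nabla S=0$. For general $c$,
$$D_hh=-G+Sh^2-f_3h+c(Hh-SI),$$
which adds $cHN$. The three undifferentiated curvature terms in the commutator add $2cC+2cC+c(HN-C)$. This gives (4).

## 3. A maximum principle without completeness

Fix $n,c,H,S$. A *formal solution* consists of a Riemannian metric, an orthonormal frame and a symmetric tensor $h$, with coefficients in $\mathbb R[[x_1,\dots,x_n]]$. They must satisfy the Gauss and Codazzi equations, $\operatorname{tr}h=H$ and $|h|^2=S$.

Taylor expansion at any point of an actual hypersurface gives a formal solution. The tensor identities of Section 2 hold for formal solutions.

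Let $J_k$ be the array of components of $h,\nabla h,\dots,\nabla^kh$. Let $\Omega_k$ be the set of values $J_k(0)$ over all formal solutions. It is $O(n)$-invariant.

**Lemma 1.** *Each $\Omega_k$ is compact.*

*Proof.* Let $\mathcal P_k$ be the algebra generated by complete contractions of products of $h,\dots,\nabla^kh$. By (2) and the Gauss and Ricci equations, $\Delta\nabla^jh$ is a universal polynomial in $h,\dots,\nabla^jh$. Hence $\Delta\mathcal P_{k-1}\subset\mathcal P_k$. By (2), $N\in\mathcal P_0$. The formula
$$|\nabla^{k+1}h|^2=\tfrac12\Delta|\nabla^kh|^2-\langle\nabla^kh,\Delta\nabla^kh\rangle$$
shows inductively that $|\nabla^{k+1}h|^2$ equals a universal element of $\mathcal P_k$. Thus every $\Omega_k$ is bounded.

In normal coordinates with a radially parallel frame, each Taylor coefficient of a formal solution is a universal polynomial in some $J_k(0)$. So any sequence of solutions in this form has a coefficientwise convergent subsequence. Its limit is a formal solution. ∎

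Let $\mathbb F$ be the real closed field of real Puiseux series in a positive infinitesimal $t$. A *formal curve* is an element $\gamma\in(t\mathbb R[[t]])^n$. A semialgebraic set $\mathcal E$ has an extension $\mathcal E_{\mathbb F}$, defined by the same formula. By the Tarski–Seidenberg principle, extension respects inclusions, polynomial images and closures [4, Chapter 5].

**Proposition 2.** *If $\mathcal E$ is semialgebraic and contains $\Omega_k$, then $J_k(\gamma(t))\in\mathcal E_{\mathbb F}$ for every formal solution and every formal curve $\gamma$.*

*Proof.* Let $u^1,\dots,u^s$ be the coefficients of the frame, the coframe, the connection and $h$. The defining equations and the components of $J_k$ are polynomials in the $\partial^\alpha u^j$. Let $\mathcal A\subset\mathbb R[[x]]$ be the algebra generated by all the $\partial^\alpha u^j$.

If $\chi:\mathcal A\to\mathbb R$ is an $\mathbb R$-algebra homomorphism, then
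$$f\longmapsto\sum_\alpha\chi(\partial^\alpha f)\,x^\alpha/\alpha!$$
is a homomorphism commuting with derivatives. It sends $u$ to another formal solution. Hence $\chi(J_k)\in\Omega_k$.

The next step is a standard argument of differential algebra (compare [14]). Order the symbols $\partial^\alpha u^j$ by $|\alpha|$, then lexicographically by $\alpha$, then by $j$. List them as $w_1,w_2,\dots$. This order is compatible with differentiation.

Call $w_i$ *dependent* if it is algebraic over $\mathbb R(w_1,\dots,w_{i-1})$. In that case, clear denominators in its minimal polynomial, and let $s_i\ne0$ be the derivative of that polynomial at $w_i$. Differentiating the relation shows that every proper derivative $w_l$ of $w_i$ satisfies
$$s_iw_l\in\mathbb R[w_1,\dots,w_{l-1}].$$

By Dickson's lemma, all dependent symbols are derivatives of finitely many of them. Let $g$ be the product of the corresponding $s_i$. For large $l$, the element $w_l$ either lies in $\mathbb R[w_1,\dots,w_{l-1},1/g]$ or is transcendental over it. So for large $r$, every homomorphism
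$$\chi:\mathcal B=\mathbb R[w_1,\dots,w_r,1/g]\longrightarrow\mathbb R$$
extends to $\mathcal A[1/g]$. Take $r$ so large that $\mathcal B$ contains the components of $J_k$. The values $\chi(J_k)$ then form a semialgebraic set $\Sigma\subset\Omega_k$. By Lemma 1, $\overline\Sigma\subset\mathcal E$.

If $g(\gamma(t))\ne0$, evaluation along $\gamma$ is a homomorphism $\mathcal B\to\mathbb F$, so $J_k(\gamma(t))\in\Sigma_{\mathbb F}$. In general, for each $l\ge1$, we have $g(\gamma(t)+t^lv)\ne0$ for generic $v\in\mathbb R^n$. Letting $l\to\infty$ puts $J_k(\gamma(t))$ in the closure of $\Sigma_{\mathbb F}$, hence in $\mathcal E_{\mathbb F}$. ∎

**Corollary 3 (maximum principle).** *Suppose a formal solution maximizes a semialgebraic function $\Phi$ on $\Omega_k\cap\mathcal S$, where $\mathcal S$ is semialgebraic. Suppose $J_k(\gamma(\pm t))\in\mathcal S_{\mathbb F}$, and that $\Phi$ is given there by a power series $\varphi(\pm t)$. Then $\varphi'(0)=0$ and $\varphi''(0)\le0$.*

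*Proof.* Apply Proposition 2 to the complement of $\mathcal S\cap\{\Phi>\varphi(0)\}$. It gives $\varphi(\pm t)\le\varphi(0)$. ∎

At an unconstrained maximum, taking geodesics for $\gamma$ gives the usual conditions $\nabla\Phi=0$ and $\nabla^2\Phi\le0$.

## 4. Proof of Theorem A

Suppose the principal curvatures are not constant. Write $h=aI+\phi$ with $\operatorname{tr}\phi=0$, and rescale so that $|\phi|^2=6$. The eigenvalues $\mu_i$ of $\phi$ are the roots of
$$\mu^3-3\mu=\sigma,\qquad \sigma=\det\phi\in[-2,2].$$
Put $\tau=2-c-a^2$, so that $K_{ij}=2-\tau+a(\mu_i+\mu_j)+\mu_i\mu_j$.

In this section $A,B,C,A_3,B_3$ are formed with the $\mu_i$ in place of the $\lambda_i$, and $V=N-A/2$. The Cayley–Hamilton contractions [12, Lemma 4.1] give
$$2A+B=3N,\qquad A_3=3C+\sigma N,\qquad B_3=-\sigma N/2.$$
From (1) and (2),
$$N=18\tau-9a\sigma,\quad \Delta\sigma=2C+18a-9\tau\sigma,\quad D_\phi\sigma=10V+36-9\sigma^2-2N.\tag{5}$$
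Identity (3), and identity (4) minus $a$ times (3), become
$$|\nabla^2h|^2+30V+24aC-9\tau N+\tfrac{81}2a(2a-\tau\sigma)=0,\tag{I}$$
$$\sum\mu_lh_{ijkl}^2-3\mathscr J+3(5-\tau)C+69aV-9(\sigma+a)N+\tfrac{81}2a(4-\sigma^2)=0.\tag{II}$$

Say that a formal solution has a *nonconstant axis* if there is a unit vector $e_1$ with two properties:

- every $\nabla^kh(0)$ is invariant under the half-turn $\iota$ about $e_1$;
- $\mu=\phi(\gamma',\gamma')$ is nonconstant along the geodesic $\gamma$ tangent to $e_1$.

The next two propositions contradict each other, and so prove Theorem A.

### 4.1. Finding an axis

**Proposition 4.** *If $\sigma$ is not constant on $\Omega_0$, some formal solution has a nonconstant axis.*

*Proof.* We first describe how symmetry propagates. Suppose $h,\dots,\nabla^{k-1}h$ are $\iota$-invariant at $0$, with $k\ge2$. By the Codazzi and Ricci equations,
$$T=\nabla^kh(0)-\iota^*\nabla^kh(0)$$
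is totally symmetric. Regard it as a linear functional on polynomials of degree $k+2$. It kills $\iota$-even polynomials. Differentiate $H$ and $S$ $k$ times, and the first equation of (5) $k-1$ times. This shows that $T$ also kills the ideal
$$\mathcal I=\big(|x|^2,\ \phi(x,x),\ \nabla h(x,x,x)\big).$$
If $k\ge3$, differentiating (I) and (II) $k-2$ times shows that $T$ kills the multiples of
$$\nabla^2h(x,x,x,x),\qquad 2\nabla^2h(x,x,x,\phi x)-3|\nabla h(x,x,\cdot)|^2.\tag{6}$$

Next we choose an extreme value of $\sigma$ on $\Omega_0$. The affine function $N=18\tau-9a\sigma$ is not identically zero. Otherwise $a=\tau=0$ and $h$ is parallel, which by (1) forces $\sigma=\pm2$ and makes our hypersurface isoparametric. So $N$ vanishes at no more than one extreme value.

Call a value *exceptional* if $\tau=1$ and $\sigma=2a$. If one extreme value is exceptional and $N=0$ at the other, then $|a|\le1$ and $a\sigma=2$ at the latter. This forces the two values to coincide. Hence there is a nonexceptional extreme value $\sigma_*$ with $N>0$.

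**Case 1: $|\sigma_*|<2$.** Take a formal solution with $\sigma(0)=\sigma_*$. Corollary 3 gives $\nabla\sigma=0$ at $0$. The eigenvalues are distinct, so (1) gives $h_{iik}=0$. Thus $h_{123}\ne0$ and $C=V=0$.

If all $\nabla_k\nabla_k\sigma$ vanished, (5) would give $\tau=1$ and $\sigma_*=2a$. So we may assume $\nabla_1\nabla_1\sigma\ne0$. The half-turn about $e_1$ preserves $h$ and $\nabla h$.

Modulo the two quadrics in $\mathcal I$, the squares $x_i^2$ are nonzero multiples of one another. Every $\iota$-odd monomial of degree at least four is therefore congruent to a multiple of $x_1x_2x_3\in\mathcal I$. Inductively $T=0$ for all $k$, and we have a nonconstant axis.

**Case 2: $|\sigma_*|=2$.** After reversing the normal if necessary, $\sigma_*=2$. Among formal solutions with $\sigma(0)=2$, choose one minimizing $C$.

Let $e_0$ be a unit eigenvector for the simple eigenvalue $2$. Let $e_\pm$ be conjugate null vectors in the complexified $(-1)$-eigenspace, with $\langle e_+,e_-\rangle=1$. By (1), the only possibly nonzero components of $\nabla h$, up to symmetry and conjugation, are
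$$u=h_{0++},\qquad \alpha=h_{+++}.$$
Here $N=6|u|^2+2|\alpha|^2$. In the coordinates $x=x_0e_0+ze_++\bar ze_-$,
$$\mathcal I=\big(x_0^2,\ z\bar z,\ \alpha z^3+\bar\alpha\bar z^3+3x_0(uz^2+\bar u\bar z^2)\big).$$

*Suppose $\alpha=0$.* Then $u\ne0$. Take $\iota(x_0,z)=(x_0,-z)$. Since $x_0z^3\in\mathcal I$, only $z^d$ and $\bar z^d$ survive in degree $d\ge4$. For $d=4$ they are even.

The coefficients of $z^4$ in (6) are $h_{++++}$ and $-2h_{++++}-3u^2$, which cannot both vanish. So $T$ also kills $z^d$ and $\bar z^d$ for $d\ge5$. Thus every $\nabla^kh(0)$ is invariant. On the axis, $\frac32\mu^2+2|h_{++}|^2=6$ and $h_{++}'(0)=u\ne0$, so $\mu$ is nonconstant.

*Suppose $\alpha\ne0$.* Extend $e_0$ as a formal eigenvector field, and extend $e_\pm$ accordingly. The function $h_{++}$ has differential $u\,dx_0+\alpha\,dz$, of real rank two. Its zero set is a formal curve on which $\sigma\equiv2$, with tangent
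$$v=e_0-(u/\alpha)e_+-(\bar u/\bar\alpha)e_-.$$
Corollary 3 gives $\nabla_vC=0$.

We have $G_{++}=0$ and $G_{0+}=\alpha\bar u$. By the Ricci identity, components of $\nabla^2h$ are symmetric unless their indices are $0,0,+,-$. Hence (1) gives
$$h_{00++}=h_{+++-}=0,\qquad h_{0++-}=\alpha\bar u/6.$$
Since $\nabla N=-9a\nabla\sigma=0$ at $0$, there is a real $\beta$ with
$$h_{+++0}=i\beta\alpha,\qquad h_{++++}=-\tfrac12u^2-3i\beta\alpha\bar u/\bar\alpha.\tag{7}$$
With $\omega=u^3\bar\alpha/\alpha$, it follows that
$$0=\nabla_vC=\langle G,\nabla_vh\rangle-4\operatorname{Re}(\bar\alpha\,h_{+++v})=-4\operatorname{Re}\omega-2\operatorname{Re}\omega.$$

A rotation of the double eigenspace multiplies $(u,\alpha)$ by $(e^{2i\psi},e^{3i\psi})$. Since $\operatorname{Re}\omega=0$, we can make $\alpha$ real and $u$ purely imaginary. By (7), $h_{+++0}$ is then imaginary and $h_{++++}$ is real.

The half-turn $\iota(x_0,z)=(-x_0,\bar z)$ preserves $h$ and $\nabla h$. For $k=2$, the functional $T$ kills $z^4$, $x_0z^3$ and their conjugates, so $T=0$. Multiplying the cubic in $\mathcal I$ by $x_0z$ and by $z^2$ shows that $\mathcal I$ contains every homogeneous polynomial of degree at least five. So all higher derivatives are invariant too. On the axis, $\mu'(0)=\alpha/\sqrt2\ne0$. ∎

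### 4.2. The two identities along an axis

**Proposition 5.** *No formal solution has a nonconstant axis.*

*Proof.* **Step 1: reduction to two ordinary differential equations.** Use a parallel frame along the axis, with $e_1=\gamma'$. By Taylor's formula, components with an odd number of indices in $\{2,3\}$ vanish. Write
$$\phi=\mu\oplus(-\tfrac12\mu I+q),$$
where $q$ is a trace-free symmetric $2\times2$ matrix. Identify such a matrix with its first row, and use the Euclidean dot product. Put
$$X=(\mu')^2\ne0,\qquad y=\mu'',\qquad r=q\cdot q=\tfrac34(4-\mu^2)\ne0,$$
$$\theta=2\mu^2+a\mu+\tau-2,\qquad K=K_{23}=\mu^2-a\mu-\tau-1.$$
Then
$$R:=q'\cdot q'=\tfrac16N-\tfrac5{12}X,\qquad G=(\tfrac32X+2R)\oplus\big(\tfrac13(N-X)I-2\mu'q'\big).$$
Consequently $C=4\mu X$ and $V=(1+\mu^2)X$.

By the Ricci identity, the block $(h_{11ij})_{i,j\ge2}$ equals $mI+p$, where
$$m=-\tfrac12y-\tfrac32\tau\mu+\tfrac32a(\mu^2-2),\qquad p=q''+\theta q.$$
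Define $P=p\cdot q$, $\mu'Q=p\cdot q'$, $Z=p\cdot p$ and $E=P-2rK$. Differentiating $r$ and $R$ gives
$$P=-\tfrac34\mu y-\tfrac13X-\tfrac16N+\theta r,\qquad Q=-\tfrac5{12}y-\tfrac94a(\mu^2-1)-\tfrac34\mu\theta.$$
In particular, $E=\frac32\mu m+\frac13(N-X)$. Since $\det(q,p)=\det(q,q')'$,
$$rZ=P^2+\frac{X}{4\Gamma}\Big(\frac{d\Gamma}{d\mu}\Big)^2,\qquad \Gamma:=\det(q,q')^2=\tfrac16rN-\tfrac14(\mu^2+5)X.\tag{8}$$
Here $dX/d\mu=2y$, and the last term of $rZ$ is read as zero if $\Gamma=0$.

Now rotate the frame over $\mathbb F$ so that $q=(\rho,0)$, with $\rho^2=r$. Put $w=(\frac32\mu p-2\mu'q')/\rho$, so that $w_1=\frac32\mu(P+X)/r$. Equations (1) determine the remaining components:
$$\begin{aligned}
h_{2222}+h_{3322}&=-m-p_1,& h_{2222}-h_{3322}&=-E/\rho-w_1,\\
h_{3333}+h_{2233}&=-m+p_1,& h_{3333}-h_{2233}&=E/\rho-w_1,\\
h_{2223}+h_{3323}&=-p_2,& h_{2223}-h_{3323}&=-w_2.
\end{aligned}$$
Let $N_l=\sum_{ijk}h_{ijkl}^2$. Summing these components gives
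$$\begin{aligned}
N_1&=\tfrac52y^2+6(Z-2\theta P+\theta^2r),\\
N_2+N_3&=8m^2+8Z-4KE+\tfrac1r\big[\tfrac92\mu^2Z-12\mu XQ+8XR-3\mu m(P+X)\big],\\
\rho(N_2-N_3)&=16mP-2mE+3\mu Z-4XQ-12\mu K(P+X),\\
\mathscr J&=Xy+2R(m-y)-2XQ-\tfrac32\mu(\theta-K)X-\tfrac12mX\\
&\qquad+\tfrac\mu r\big[3R(P-X)+\tfrac98\mu mX+\tfrac92\mu XQ\big].
\end{aligned}$$
The equations (I) and (II)$-\mu$(I) become $F_1=F_2=0$, where
$$\begin{aligned}
F_1={}&N_1+N_2+N_3+(30+30\mu^2+96a\mu)X-9\tau N+\tfrac{81}2a(2a-\tau\sigma),\\
F_2={}&\rho(N_2-N_3)-\tfrac32\mu(N_2+N_3)-3\mathscr J\\
&+\big[(30-12\tau)\mu-30\mu^3+a(69-27\mu^2)\big]X\\
&-9(\sigma+a-\tau\mu)N+\tfrac{81}2a(4-\sigma^2-2a\mu+\tau\sigma\mu).
\end{aligned}$$
These are rational in $\mu,X,y$, because $\sigma=\mu^3-3\mu$ and $N=18\tau-9a\sigma$.

**Step 2: the leading term at $\mu=\infty$.** Put $X=\xi\mu^4$ and $y=\eta\mu^3$. For $\xi\ne0$, as $\mu\to\infty$,
$$\mu^{-6}F_1\to\tfrac8{27}(3\eta-4\xi)(3\eta-5\xi)+\tfrac{14}3\xi-6,\qquad \mu^{-7}F_2\to12\eta-22\xi+18.\tag{9}$$

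Suppose $X$ were transcendental over $\mathbb R(\mu)$. Then $\Gamma\ne0$, and $F_1=0$ makes $\eta$ algebraic over $\mathbb R(\xi)(\mu)$. Extend the place $\mu=\infty$ of this field. The limiting coefficient of $\eta^2$ is nonzero, so $\eta$ has finite residue and both limits in (9) vanish. Eliminating $\eta$ gives $\xi(\xi+9)=0$, contradicting transcendence.

So $X$ is algebraic over $\mathbb R(\mu)$. It has a complex Puiseux expansion at infinity satisfying the same differential equations. Let $k$ be its leading exponent.

- If $k>4$, then $F_1\sim\frac2{27}(3k-8)(3k-10)X^2/\mu^2\ne0$.
- If $k<4$, the last term of $rZ$ in (8) is $O(X\Gamma/\mu^2)=o(\mu^8)$, and $F_1\sim-6\mu^6$.

Hence $k=4$. Setting $\eta=2\xi$ in (9) gives $X\sim-9\mu^4$.

**Step 3: the next terms.** Linearize (9) at $(\xi,\eta)=(-9,-18)$. A correction to $X$ with leading term $x\mu^k$, $k<4$, changes $\mathbf F=(\mu^{-6}F_1,\mu^{-7}F_2)$ by
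$$x\,(42-12k,\ 6k-22)\,\mu^{k-4}+o(\mu^{k-4}).\tag{10}$$
The vector $(42-12k,\,6k-22)$ is never zero. So the leading error of any approximation $X_0\sim-9\mu^4$ must be cancelled by a term (10) of the same order.

We use three approximations. In the table, $\epsilon=\mu^{-2}$, and each column is truncated at the order of its last entry.

| | $X_0=-9\mu^4$ | $X_0=-9\mu^4$, $a=0$ | $X_0=-9\mu^4+63\mu^2$, $a=0$, $\tau=14$ |
|---|---|---|---|
| $m/\mu^3$ | $9+\frac32a/\mu$ | $9-\frac32\tau\epsilon$ | $9-\frac{105}2\epsilon$ |
| $Q/\mu^3$ | $6-3a/\mu$ | $6+\frac34(2-\tau)\epsilon$ | $6-\frac{141}4\epsilon$ |
| $P/\mu^4$ | $15+\frac34a/\mu$ | $15+\frac34(10-\tau)\epsilon$ | $15-\frac{285}4\epsilon-6\epsilon^2$ |
| $E/\mu^4$ | $\frac{33}2-\frac34a/\mu$ | $\frac{33}2-\frac94\tau\epsilon$ | $\frac{33}2-\frac{399}4\epsilon+84\epsilon^2$ |
| $R/\mu^4$ | $\frac{15}4-\frac32a/\mu$ | $\frac{15}4$ | $\frac{15}4-\frac{105}4\epsilon+42\epsilon^2$ |
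| $Z/\mu^6$ | $-57+51a/\mu$ | $-57+(30\tau-123)\epsilon$ | $-57+759\epsilon+\frac{6873}4\epsilon^2$ |
| $\mathbf F$ | $(-36,\frac{27}2)\,a/\mu$ | $(-630-36\tau,\ 90\tau-630)\epsilon$ | $(40320,-720)\epsilon^2$ |

The first column and (10), with $k=3$, give $6x=36a$ and $4x=\frac{27}2a$. Hence $a=0$.

The second column, with $k=2$, gives $x=35+2\tau=9\tau-63$. Hence $\tau=14$ and $x=63$.

The third column, with $k=0$, gives $42x=-40320$ and $22x=-720$. These are incompatible. ∎

This proves Theorem A.

## 5. Proof of Theorem B

We use two published facts.

1. A connected biharmonic hypersurface of $\mathbb S^{n+1}$ has constant mean curvature for $n=3$ [3], $n=4$ [13] and $n=5$ [11].
2. A hypersurface of $\mathbb S^{n+1}$ with nonzero constant mean curvature is biharmonic exactly when $S=n$ (see [2]).

So assume $c=1$, $S=n$ and $H>0$. It suffices to prove $h^2=I$, since the hypersurface is then isoparametric of one of the stated types. If $H=n$, then $h=I$. Assume therefore that $H<n$.

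Equations (2) read
$$\Delta h=H(h^2-I),\qquad N=H\sum\lambda_i(1-\lambda_i^2).$$
Put $x_i=1-\lambda_i$. Since $\Delta f_3=6C+3H|h^2-I|^2$, identity (3) becomes
$$|\nabla^2h|^2+\tfrac32H^2|h^2-I|^2=\sum\big(\Psi(x_i,x_j,x_k)-n-3\big)h_{ijk}^2,\tag{11}$$
where
$$\Psi(x,y,z)=x^2+y^2+z^2-2(xy+yz+zx)+3+(2+2H)(x+y+z-3).$$
In particular, $N=0$ implies $h^2=I$.

For $n=3$, Theorem A makes the hypersurface isoparametric. Cartan's examples with three principal curvatures have scalar curvature zero, whereas ours is $3+H^2$. So $h$ is parallel, and we are done.

Now let $n\in\{4,5\}$. We show that $N=0$ on $\Omega_0$.

**Step 1: $h\le I$ on $\Omega_0$.** Maximize $h_{11}$ on $\Omega_0$. By $O(n)$-invariance, $e_1$ is an eigenvector for the largest eigenvalue $\lambda_1$. Corollary 3, in a radially parallel frame, gives $h_{11kk}\le0$. Hence $H(\lambda_1^2-1)\le0$.

Order the eigenvalues decreasingly, and put $p=x_n$ and $q=x_{n-1}$. The $x_i$ are nonnegative and $\sum x_i^2=2\sum x_i=2n-2H>0$. Thus
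$$p\ge2,\qquad 0\le q\le p,\qquad 0<2H\le2n-p^2-q^2.\tag{12}$$
Also $p<3$. Indeed, $H>0$ gives $-\lambda_n<\sqrt{(n-1)(n-\lambda_n^2)}$, so $\lambda_n^2<n-1\le4$.

**Step 2: if $p^2\le n+1$, then $\Psi<n+3$ on $[0,p]\times[0,q]^2$.** The function $\Psi$ is symmetric and convex in each variable. So it suffices to check
$$(0,0,0),\quad(p,0,0),\quad(p,q,0),\quad(p,q,q).$$
Write $p=2+u$, with $0\le u<\frac12$. Let $s$ be the sum of the three coordinates minus $3$. At all four points,
$$\Psi\le p^2+2p-3+2Hs<n+3+2Hs.$$
Only the last two points, with $s>0$, remain.

At $(p,q,0)$, put $d=p-q\in[0,2-s]$. By (12),
$$\Psi\le d^2+3+2s+s\big(2n-\tfrac12(3+s)^2-\tfrac12d^2\big)\le7+(2n-\tfrac{17}2)s-s^3<n+3.$$

At $(p,q,q)$ we have $q^2\ge2q-1=s-u$. By (12),
$$\begin{aligned}\Psi&=3(1+u)^2+s(2H-2-2u)\\&\le3(1+u)^2+s(2n-6-5u-s)\le3(1+u)^2+\tfrac14(2n-6-5u)^2.\end{aligned}$$
The last expression is convex in $u$. It is less than $n+3$ at $u=0$ and at $u=\frac12$. This proves Step 2.

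Consequently, if $p^2\le n+1$, a nonzero symmetric cubic tensor $T$ satisfies
$$\sum\big(\Psi(x_i,x_j,x_k)-n-3\big)T_{ijk}^2<0,\tag{13}$$
provided that either $q=p$ or all $T_{nnk}$ vanish.

**Step 3: $\Omega^+=\Omega_0\cap\{N>0\}$ is compact.** Otherwise there are formal solutions with $0<N\to0$. Along a subsequence, $h$ converges and $\nabla h/\sqrt N$ converges to a unit tensor $T$. By (11), the limit satisfies $h^2=I$, so $p=2$, and the left side of (13) is nonnegative.

In the limit, either $q=p$, or $q=0$. In the second case the trace relation $\sum x_iT_{iik}=0$ gives $T_{nnk}=0$. Both cases contradict (13).

**Step 4: $\Omega^+$ is empty.** Suppose not, and maximize $\lambda_n$ on $\Omega^+$. If $\lambda_n$ is simple, it is a formal power series, and Corollary 3 gives
$$h_{nnk}=0,\qquad 0\ge\nabla_k\nabla_k\lambda_n=h_{nnkk}-2\sum_{j<n}\frac{h_{njk}^2}{d_j},\qquad d_j=\lambda_j-\lambda_n.\tag{14}$$
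Whether or not $\lambda_n$ is simple, (11) and (13) now force $p^2>n+1$. By (12), $q<2<p$. So $\lambda_n$ is simple, (14) holds, and $3G_{nn}\le N$.

For $j<n$ we have $|\lambda_j|\le1$, and $\sum_{j<n}(1-\lambda_j^2)=p(p-2)$. Hence
$$N=H\sum_{j<n}d_j(1-\lambda_j^2)\le Hd_1\,p(p-2).\tag{15}$$
If $d_1=d_{n-1}$, summing (14) gives
$$0\ge Hp(p-2)-2G_{nn}/d_1\ge\tfrac13Hp(p-2)>0.$$
So $d_1>d_{n-1}$.

Now take the trace of (14) with the nonnegative weight $h-\lambda_nI$. By (1) and (2),
$$0\ge N-3G_{nn}+\sum_{i<j<n}(\lambda_i-\lambda_j)^2K_{ij}-\sum_{j,k<n}\frac{(d_j-d_k)^2}{d_jd_k}h_{njk}^2.$$
For $i,j<n$ we have $K_{ij}\ge\kappa:=\min(1,2-q)>0$. Moreover,
$$\sum_{i<j<n}(\lambda_i-\lambda_j)^2\ge\tfrac{n-1}2(d_1-d_{n-1})^2,\qquad \frac{(d_j-d_k)^2}{d_jd_k}\le\frac{(d_1-d_{n-1})^2}{d_1d_{n-1}}.$$
Using $3G_{nn}\le N$, inequality (15), $d_{n-1}=p-q$, $p<3$ and $q<2$, we obtain
$$\frac{n-1}2\,\kappa\le\frac{N}{3d_1d_{n-1}}\le H\,\frac{p(p-2)}{3(p-q)}<H.$$
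But (12) and $n\le5$ give $2H<n-1-q^2\le(n-1)\kappa$. This is a contradiction.

Thus $N=0$ at every point of the hypersurface, and (11) gives $h^2=I$. ∎
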